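\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathbb W}
\newcommand{\e}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\qs}{q_{\mathrm S}}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\RD}{\mathrm{RapDec}}

\begin{document}

\title[Sharp off-diagonal estimates for H\"ormander-type operators]
{Sharp off-diagonal estimates for H\"ormander-type oscillatory integral operators}
\author{Claude}
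\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study $L^p\to L^q$ estimates for H\"ormander-type oscillatory
integral operators on $\R^n$, $n\ge3$. Using decoupling and a concentration
argument in frequency, we prove that definite phases satisfy H\"ormander's
estimate on the critical line, with no $\e$-loss, for $q>2\frac{3n+1}{3n-3}$.
This range is optimal up to the endpoint. For every signature we also find the
exact range of the estimates with $\e$-loss in even dimensions, which completes
the results of \cite{BHR,HI}.
\end{abstract}

\maketitle

\section{introduction}

Let $n\ge3$, let $a\in C_c^\infty(\R^n\times\R^{n-1})$, and let $\phi$ be a
smooth real-valued function near $\operatorname{supp}a$. For $\ld\ge1$ consider
the operator
\begin{equation}\label{op}
T^\ld f(z):=\int_{\R^{n-1}}e^{i\phi^\ld(z;\om)}a(z/\ld;\om)f(\om)\dif\om,
\qquad \phi^\ld(z;\om):=\ld\phi(z/\ld;\om).
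\end{equation}
It is said to be of \emph{H\"ormander type} if the following two conditions hold
on $\operatorname{supp}a$.
\begin{itemize}
\item The mixed Hessian $\p^2_{\om z}\phi$ has rank $n-1$.
\item If $G(z;\om)\in\R^n$ is a unit vector in its kernel, then the matrix
$\p_\om^2\langle\p_z\phi(z;\om),G(z;\om_0)\rangle|_{\om=\om_0}$ is invertible.
\end{itemize}
If this matrix has $\sigma_+$ positive and $\sigma_-$ negative eigenvalues, the
\emph{signature} is $\sigma:=|\sigma_+-\sigma_-|$. We assume that it is constant,
and call the phase \emph{definite} when $\sigma=n-1$. Our subject is the uniform
estimate
\begin{equation}\label{unif}
\|T^\ld f\|_{L^q(\R^n)}\le C\|f\|_{L^p(\R^{n-1})},\qquad\ld\ge1,
\end{equation}
together with its weaker form
\begin{equation}\label{eps}
\|T^\ld f\|_{L^q(\R^n)}\le C_\e\ld^\e\|f\|_{L^p(\R^{n-1})},\qquad\ld\ge1,\ \e>0.
\end{equation}
By the Knapp example, either of them requires
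\begin{equation}\label{A}
\frac{n+1}{q}\le\frac{n-1}{p'}.
\end{equation}
The pairs giving equality in \eqref{A} form the \emph{critical line}.

H\"ormander \cite{Ho} asked whether \eqref{unif} holds whenever \eqref{A} is
satisfied and $q>\frac{2n}{n-1}$, and he proved this in the plane. Stein \cite{St}
obtained it in all dimensions for $q\ge\qs:=2\frac{n+1}{n-1}$. Bourgain \cite{B2}
then showed that the answer is negative in general, and that $\qs$ cannot be
lowered when $\sigma=0$. The question thus takes the following form.

\begin{problem}[H\"ormander's problem]
Given $n$ and $\sigma$, for which $(p,q)$ does \eqref{unif}, or \eqref{eps}, hold
for every H\"ormander-type operator of signature $\sigma$?
\end{problem}

Put
\[
q_0:=2\frac{2n+\sigma+2}{2n+\sigma-2},\qquad
p_0:=2\frac{2n+\sigma+2}{2n+\sigma},\qquad
q_1:=2\frac{2n+\sigma+3}{2n+\sigma-1}.
\]
On the diagonal $p=q$, the range of \eqref{eps} is $q\ge q_0$ for $n$ odd and
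$q\ge q_1$ for $n$ even. This is a theorem of Hickman--Iliopoulou \cite{HI}. It
was preceded by the results of Bourgain--Guth \cite{BG} for minimal signature and
of Guth--Hickman--Iliopoulou \cite{GHI} for definite phases. Off the diagonal, Lee
\cite{Lee} treated definite phases for $q>2\frac{n+2}{n}$ by the bilinear method.
Recently, Ballesta-Yag\"ue--Hickman--Roy \cite{BHR} found the whole range of
\eqref{eps} for $n$ odd, using the method of Wang--Wu \cite{WW}. These results
leave open the even dimensions, as well as the range of the uniform estimate on
the critical line, which $\e$-removal lemmas do not reach. In this paper we
settle the first question, and the second one up to a single exponent.

\begin{theorem}\label{thm1}
Let $n\ge3$, let $0\le\sigma\le n-1$ with $n-1-\sigma$ even, and let
$1\le p,q\le\infty$. Then \eqref{eps} holds for every H\"ormander-type operator of
signature $\sigma$ if and only if \eqref{A} holds,
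\begin{equation}\label{B}
\frac{n+1}{q}\le\frac{n-1-\sigma}{2}+\frac{\sigma}{p'},
\end{equation}
and
\begin{equation}\label{C}
\left\{\begin{aligned}
&q\ge q_0,&&\text{\rm for $n$ odd},\\
&\frac{2n+\sigma+1}{q}+\frac2p\le\frac{2n+\sigma-1}{2}
\quad\text{\rm and}\quad q\ge q_1,&&\text{\rm for $n$ even}.
\end{aligned}\right.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
Let $n\ge3$ and let $T^\ld$ be a H\"ormander-type operator of signature $\sigma$.
The uniform estimate \eqref{unif} holds in each of the following cases:
\begin{enumerate}
\item[(i)] all the inequalities in \eqref{A}, \eqref{B} and \eqref{C} hold strictly;
\item[(ii)] the phase is definite, \eqref{A} holds, and $q>2\frac{3n+1}{3n-3}$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $n$ odd, Theorem \ref{thm1} is due to \cite{BHR}. For $n$ even and
$\sigma\ge3$, the first inequality in \eqref{C} is a new restriction, so the
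answer is not obtained by replacing $q_0$ with $q_1$ in their theorem. For
instance, the range for definite phases in $\R^4$ is
\[
\tfrac5q\le\tfrac3{p'},\qquad\tfrac{12}q+\tfrac2p\le5,\qquad q\ge\tfrac{14}5 .
\]
On the critical line, Theorem \ref{thm1} forces $q\ge\qs$ when $\sigma<n-1$, which
is Stein's range. When $\sigma=n-1$ it forces $q\ge2\frac{3n+1}{3n-3}$, for both
parities of $n$. Hence Theorem \ref{thm2}\,{\rm(ii)} is sharp on this line up to
the endpoint.
\end{remark}

The main point in Theorem \ref{thm2}\,(ii) is to replace the loss $\ld^\e$ by a
loss which respects parabolic rescaling. Suppose that $|f|\le\chi_E$, and consider
the set where $|T^\ld f|>|E|/D$. We show that only $D^{O(1)}$ frequency balls of
volume $D^{O(1)}|E|$ matter there, and that distant balls do not interact. After
rescaling each cluster of balls, an estimate slightly off the critical line costs
only $D^\e$. This is absorbed by a small change of $q$.

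Section \ref{sec2} contains the normalization of the phase and the wave packet
decomposition. Theorems \ref{thm1} and \ref{thm2} are proved in Sections
\ref{sec3} and \ref{sec4}. The appendix gives an application to eigenfunctions and
lists the boundary cases that are not covered.

\medskip
{\bf Notations.} We write $d:=n-1$, $\nu:=(d-\sigma)/2$ and
$z=(x,t)\in\R^d\times\R$. Given $p$ and $q$, we set
\[
\alpha:=\tfrac12-\tfrac1p,\qquad\beta:=\tfrac12-\tfrac1q .
\]
The ball of radius $L$ about the origin of $\R^d$ is $B^d_L$, and
$\Sigma_\ld:=\R^d\times[-\ld,\ld]$. Constants implicit in $\lesssim$ and $\sim$ may
depend on the exponents, on small auxiliary parameters and on bounds for the
phase, but never on $\ld$ or on other scales. A quantity which is $O_N(R^{-N})$
for every $N$ is denoted by $\RD(R)$.

\section{preliminaries}\label{sec2}

Fix a diagonal $d\times d$ matrix $Q$ with entries $\pm1$ and signature $\sigma$,
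and a small constant $c_n>0$.

\begin{definition}[Admissible phases]
A family of phases
\begin{equation}\label{normal}
\phi(z;\om)=x\cdot\om+\tfrac t2\langle Q\om,\om\rangle+\psi(z;\om),
\qquad(z;\om)\in\R^n\times B^d_4,
\end{equation}
is admissible if $\psi$ and each of its derivatives are bounded uniformly over the
family, and $|\p_z\p_\om^\gamma\psi|\le c_n$ for $|\gamma|=1,2$.
\end{definition}

For such phases we write
\[
Tf(z):=\int e^{i\phi^\ld(z;\om)}f(\om)\dif\om .
\]
The estimates that we prove for admissible phases are uniform over the family.

We recall the usual reduction to this form. Near a point $(z_0;\om_0)$, take
$\p_\om\phi(z;\om_0)$ as the new variable $x$ and move the point to the origin.
Subtract from $\phi$ functions of $z$ alone and of $\om$ alone. After a linear
change of variables,
\[
\phi=x\cdot\om+\tfrac t2\langle Q\om,\om\rangle+O\big(|x||\om|^2+|t||\om|^3+t^2|\om|^2\big).
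\]
The remainder of $\kappa^{-3}\phi(\kappa^2x,\kappa t;\kappa\om)$ is $O(\kappa)$ on
compact sets, with all derivatives. We fix a small $\kappa$ and cut the remainder
off outside a large ball. This gives \eqref{normal} with
$\psi\in C_c^\infty(\R^n\times\R^d)$ and $\|\psi\|_{C^5}\ll c_n$; we call such a
phase \emph{reduced}. The amplitude is removed by a partition of unity and a
Fourier expansion in $\om$. To prove \eqref{unif} or \eqref{eps} it is therefore
enough to bound $Tf$ on $\{|z|\le\ld\}$, for $\phi$ reduced and $f$ supported in
$B^d_1$.

\begin{lemma}\label{basic}
Let $\phi$ be admissible, $L<4$, and $\Psi(\om):=\phi^\ld(z;\om)-\phi^\ld(z';\om)$.
Then
\begin{equation}\label{twopt}
|\nabla\Psi(\om)|+|\nabla\Psi(\om')|\gtrsim|z-z'||\om-\om'|,\qquad\om,\om'\in B^d_4,
\end{equation}
and for $\chi\in C_c^\infty(B^d_L)$ and some $N=N(n)$,
\begin{equation}\label{disp}
\Big|\int e^{i\Psi}\chi\dif\om\Big|\lesssim\|\chi\|_{C^N}(1+|z-z'|)^{-d/2}.
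\end{equation}
If $|x-x'|\ge10|t-t'|$, the exponent $d/2$ may be replaced by $n$. Moreover, for
$f$ supported in $B^d_L$,
\begin{align}
\|Tf(\cdot,t)\|_{L^2(\R^d)}&\lesssim\|f\|_2,\label{energy}\\
\|Tf\|_{L^q(\R^n)}&\lesssim\|f\|_p\quad\text{on the critical line, for }q\ge\qs .\label{stein}
\end{align}
\end{lemma}

\begin{proof}
All derivatives of $\Psi$ are $O(|z-z'|)$, and
\[
\nabla\Psi=x-x'+(t-t')Q\om+O(c_n|z-z'|),\qquad\nabla^2\Psi=(t-t')Q+O(c_n|z-z'|).
\]
If $|x-x'|\ge10|t-t'|$, then $|\nabla\Psi|\gtrsim|z-z'|$. Otherwise
$|t-t'|\sim|z-z'|$, so that
$|\nabla\Psi(\om)-\nabla\Psi(\om')|\gtrsim|z-z'||\om-\om'|$. This proves
\eqref{twopt}. We get \eqref{disp} by integration by parts in the first case and
by stationary phase in the second. Schur's test now gives \eqref{energy}. The
$TT^*$ argument with \eqref{disp}, \eqref{energy} and the
Hardy--Littlewood--Sobolev inequality gives Stein's estimate \eqref{stein} for
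$q=\qs$. Interpolation with the $L^1\to L^\infty$ bound gives the rest.
\end{proof}

\noindent{\bf Parabolic rescaling.}
Let $\phi$ be reduced, $|\om_0|\le1$ and $0<\rho\le1$. Let $\Gamma(\cdot,t)$ be the
inverse of the diffeomorphism $x\mapsto\p_\om\phi(x,t;\om_0)$ of $\R^d$, and put
\[
\tilde\psi(x,t;\eta):=\int_0^1(1-s)\big\langle\p_\om^2\psi\big(\Gamma(\rho x,t),t;\om_0+s\rho\eta\big)\eta,\eta\big\rangle\dif s .
\]
The derivatives of $\Gamma$ of positive order are bounded. Hence the phases
\eqref{normal} with remainders $\tilde\psi$ form an admissible family as $\om_0$
and $\rho$ vary. Let $\tilde T$ be the corresponding operator with parameter
$\ld\rho^2$. By Taylor's formula,
\begin{equation}\label{resc}
|Tf(z)|=\rho^d|\tilde T\tilde f(\tilde z)|,\qquad
\tilde f(\eta):=f(\om_0+\rho\eta),\quad
\tilde z:=\big(\rho\,\p_\om\phi^\ld(z;\om_0),\rho^2t\big).
\end{equation}
The map $z\mapsto\tilde z$ takes $\Sigma_\ld$ onto $\Sigma_{\ld\rho^2}$ and has
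Jacobian $\sim\rho^{d+2}$. Suppose that $\ld\rho^2\ge1$ and $p,q\ge2$. A uniform
$L^p(B_1^d)\to L^q(\Sigma_\ld)$ bound for admissible phases then implies
\begin{equation}\label{resc2}
\|Tf\|_{L^q(\Sigma_\ld)}\lesssim\rho^{\frac d{p'}-\frac{d+2}q}\|f\|_p,
\qquad\operatorname{supp}f\subset B(\om_0,\rho).
\end{equation}
If $\ld\rho^2<1$, then \eqref{resc2} holds for all $p,q\ge2$. Indeed,
\eqref{energy} gives $\|Tf\|_{L^q(\Sigma_\ld)}\lesssim\ld^{1/q}\|f\|_{q'}$, and we
apply H\"older's inequality.

Rescaling turns a ball into a long piece of a slab, so we need to pass from cubes
to slabs. We use the pseudo-locality argument of Gao--Miao--Zheng
\cite[Section 2]{GMZ}.

\begin{lemma}\label{slab}
Let $\phi$ be admissible and $2\le p\le q<\infty$. Suppose that
$\|Tf\|_{L^q(B)}\le M\|f\|_p$ for all cubes $B$ of side $\ld$ and all $f$ supported
in $B^d_{7/2}$. Then $\|Tf\|_{L^q(\Sigma_{2\ld})}\lesssim(M+1)\|f\|_p$ for all $f$
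supported in $B^d_3$.
\end{lemma}

\begin{proof}
Write $f(\om)=\int e^{-iy\cdot\om}g(y)\dif y$. Take $\zeta\in C_c^\infty(\R^d)$ with
$\sum_{k\in\Z^d}\zeta(\cdot-k)=1$, and define $f_k$ by replacing $g$ with
$\zeta(\cdot/\ld-k)g$. Interpolation between $p=2$ and $p=\infty$ gives
$\sum_k\|f_k\|_p^p\lesssim\|f\|_p^p$. Let $\chi\in C_c^\infty(B^d_{7/2})$ equal $1$
on $B^d_3$, so that $f=\sum_k\chi f_k$.

For $|t|\le2\ld$, every $\om$-derivative of $\phi^\ld-x\cdot\om$ is $O(\ld)$.
Therefore
\[
\int e^{i(\phi^\ld(z;\om)-y\cdot\om)}\chi(\om)\dif\om=\RD(|x-y|),\qquad|x-y|\ge C\ld .
\]
By Young's inequality, the terms with $|k-x/\ld|\ge C'$ contribute $O(\|g\|_2)$ to
the norm in $L^q(\Sigma_{2\ld})$. Only $O(1)$ terms remain on each cube of side
$\ld$, and each $k$ occurs for $O(1)$ cubes. We apply the hypothesis to these terms
and sum, using $q\ge p$.
\end{proof}

\noindent{\bf Wave packets.}
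Let $f$ be supported in $B^d_L$ with $L<4$, and let $R\le\ld$ be a large power of
$4$. Let $B$ be a cube of side $R$ and center $z_B$, and put
$\Phi(z;\om):=\phi^\ld(z;\om)-\phi^\ld(z_B;\om)$. We denote by $\theta$ the dyadic
cubes of side $R^{-1/2}$ which meet $\operatorname{supp}f$, and by $\om_\theta$
their centers. Let $\zeta_\theta$ be a standard bump function which equals $1$ on
$\theta$ and is supported in $2\theta$. Expanding
$e^{i\phi^\ld(z_B;\cdot)}f\chi_\theta$ in a Fourier series, we get
\[
f=\sum_{P=(\theta,v)}f_P,\qquad
f_P:=c_P|\theta|^{-1/2}e^{-i\phi^\ld(z_B;\om)-iv\cdot\om}\zeta_\theta(\om),\qquad
v\in R^{1/2}\Z^d .
\]
For each $\theta$ and each set $\mathcal V$ of lattice points,
\begin{equation}\label{orth}
\Big\|\sum_{v\in\mathcal V}f_{(\theta,v)}\Big\|_2^2\lesssim
\sum_{v\in\mathcal V}|c_{(\theta,v)}|^2\lesssim\|f\|_{L^2(\theta)}^2 .
\end{equation}
The $\om$-derivatives of $\Phi$ are $O(R)$ on $2B$. So, for any fixed $N>n$,
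integration by parts gives
\begin{equation}\label{packet}
|Tf_P|\lesssim R^{-d/4}|c_P|w_P\ \text{ on }2B,\qquad
w_P(z):=\big(1+R^{-1/2}|\p_\om\Phi(z;\om_\theta)-v|\big)^{-N}.
\end{equation}
The packets with $|v|>CR$ contribute $\RD(R)\|f\|_2$ to $Tf$ on $2B$, and we always
discard them. There remain $O(R^d)$ packets.

For $p\ge2$ we shall also use the norms
\[
\|f\|_{p,R}:=\Big(\sum_\theta|\theta|^{1-p/2}\|f\|_{L^2(\theta)}^p\Big)^{1/p}.
\]
By H\"older's inequality they increase with $R$, and
$\|f\|_2\lesssim\|f\|_{p,R}\le\|f\|_p$.

\section{Proof of Theorem \ref{thm1}}\label{sec3}

We quote two results. The first is the diagonal estimate of Hickman--Iliopoulou,
in the local form recorded in \cite[Theorem 1.5]{BHR}.

\begin{theorem}[\cite{HI}]\label{HIthm}
Let $n$ be even and let $T^\ld$ be a H\"ormander-type operator of signature
$\sigma$. Then
\[
\|T^\ld f\|_{L^{q_1}(B)}\lesssim_\e R^\e\|f\|_{q_1}
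\]
for all balls $B$ of radius $1\le R\le\ld$.
\end{theorem}

The second is the $\ell^2$ decoupling theorem of Bourgain--Demeter for paraboloids
of any signature.

\begin{theorem}[\cite{BD1,BD2}]\label{dec}
Let $Q'$ be a symmetric $d\times d$ matrix of signature $\sigma$ whose eigenvalues
have modulus in $[\frac12,2]$, and let $1\le A\le K$. For $\xi$ in a
$K^{-1}$-separated subset of $[-1,1]^d$, let $G_\xi$ have Fourier support in
\[
\big\{(\eta,s):|\eta-\xi|\le AK^{-1},\ |s-\tfrac12\langle Q'\eta,\eta\rangle|\le AK^{-2}\big\}.
\]
If $0\le\beta\le\frac1{d+2-\nu}$, then
\[
\Big\|\sum_\xi G_\xi\Big\|_q\lesssim_\e A^{O(1)}K^{\nu\beta+\e}\Big(\sum_\xi\|G_\xi\|_q^2\Big)^{1/2}.
\]
\end{theorem}

The factor $A^{O(1)}$ comes from splitting the points $\xi$ into $O(A^d)$ families
which are $CA/K$-separated.

From Theorem \ref{dec} we derive a refined decoupling inequality. Such inequalities
originate in \cite{GIOW}; see \cite{ILX,BHR} for variable coefficients and
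\cite{CLPY} for a weighted formulation. We give a proof because we need even $n$
and uniformity in the phase. The approximation by paraboloids on small boxes
follows \cite{BHS}.

\begin{lemma}\label{refined}
Let $\phi$ be admissible and $0\le\beta\le\frac1{d+2-\nu}$. For a set $\W$ of wave
packets put $F:=\sum_{P\in\W}Tf_P$ and $m:=\sum_{P\in\W}|c_P|^2w_P$. Then for all
$\mu>0$,
\begin{equation}\label{ref}
\int_{B\cap\{m\le\mu\}}|F|^q\lesssim_\e
R^{\frac q2(1-(d+2-\nu)\beta)+\e}\,\mu^{\frac q2-1}\sum_{P\in\W}|c_P|^2 .
\end{equation}
\end{lemma}

\begin{proof}
It suffices to estimate $\int_B|F|^qm^{1-q/2}$. For a dyadic cube $\tau$, let
$F_\tau$ and $m_\tau$ be the sums over the packets with $\theta\subset\tau$, and let
$b_\tau$ be the sum of their $|c_P|^2$. Cubes with $b_\tau=0$ are omitted. Note that
$m_\tau\gtrsim R^{-N}b_\tau$ on $2B$. Set
\[
S(\rho,\Omega):=\sum_{\tau\text{ of side }\rho}\int_\Omega|F_\tau|^qm_\tau^{1-q/2}.
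\]
Let $\delta>0$ be small and let $K\sim R^\delta$ be dyadic. We claim that for
dyadic $\rho\in[K^2R^{-1/2},K^{-2}]$ and $\Omega\subset\frac32B$,
\begin{equation}\label{step}
S(\rho,\Omega)\lesssim K^{q\nu\beta+O(\delta)}S(\rho/K,\Omega')+\RD(R)\sum_{P\in\W}|c_P|^2,
\end{equation}
where $\Omega'$ is the $O(R/K^2)$-neighborhood of $\Omega$.

Fix $\tau$ of side $\rho$ and center $\om_\tau$. We use the coordinates $(y,t)$ with
$y=\p_\om\Phi(z;\om_\tau)$, whose Jacobian is $\sim1$. By Taylor's formula,
\[
\Phi(z;\om_\tau+\eta)-\Phi(z;\om_\tau)=y\cdot\eta+\tfrac{t-t_B}2\langle Q\eta,\eta\rangle+\mathcal E(y,t;\eta),
\]
where $|\nabla_{y,t}^k\mathcal E|\lesssim\ld^{1-k}|\eta|^2$ for $k\ge1$ and
$|\nabla_{y,t}\p_\eta\mathcal E|\lesssim|\eta|$. Tile $(y,t)$-space by boxes $\Delta$
with sides $K^2/\rho$ in $y$ and $K^2/\rho^2$ in $t$. Their diameter is $O(R/K^2)$.
If $\theta\subset\tau$, then $\p_\om\Phi(z;\om_\theta)$ varies by
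$O(K^2/\rho)=O(R^{1/2})$ on $2\Delta$. So for $\tau'\subset\tau$ the weight
$m_{\tau'}$ is comparable on $2\Delta$ to its value at the center $(y_0,t_0)$.

Let $\Delta$ meet $\Omega$. Write
$\p_t\mathcal E(y_0,t_0;\eta)=\frac12\langle(Q'-Q)\eta,\eta\rangle+O(|\eta|^3)$, where
$Q'=Q+O(c_n)$. Up to a function of $\eta$ alone, the phase above equals
\[
(y-y_0)\cdot\eta+\tfrac{t-t_0}2\langle Q'\eta,\eta\rangle+\mathcal R(y,t;\eta).
\]
Let $|\eta|\lesssim\rho$, and measure derivatives in the variables in which $2\Delta$
is a unit cube. The first derivatives of $\mathcal R$ are then
$O(K^2\rho+K^4\rho^{-2}\ld^{-1})$, and those of order $k\ge2$ are
$O(K^2(K^2\rho^{-2}\ld^{-1})^{k-1})$. All these bounds are $O(1)$. Hence, if
$\zeta_\Delta$ is a bump function equal to $1$ on $\Delta$ and supported in
$2\Delta$, then $\zeta_\Delta e^{i\mathcal R}$ is a bump function adapted to
$2\Delta$, uniformly in $\eta$.

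Pass to the variables $(\rho(y-y_0),\rho^2(t-t_0))$, and truncate the Fourier
transform of $\zeta_\Delta e^{i\mathcal R}$ to the ball of radius $K^{\delta-2}$. Let
$\tau'$ run over the subcubes of $\tau$ of side $\rho/K$. Up to errors
$\RD(R)b_\tau^{1/2}$ in $L^q$, the functions
$\zeta_\Delta e^{-i\Phi(z;\om_\tau)}F_{\tau'}$ satisfy the hypothesis of Theorem
\ref{dec} with $A\sim K^\delta$. Therefore
\[
\int_\Delta|F_\tau|^q\lesssim K^{q\nu\beta+O(\delta)}
\Big(\sum_{\tau'}\|F_{\tau'}\|_{L^q(2\Delta)}^2\Big)^{q/2}+\RD(R)b_\tau^{q/2}.
\]
By H\"older's inequality, with the weights evaluated at $(y_0,t_0)$,
\[
\Big(\sum_{\tau'}\|F_{\tau'}\|_{L^q(2\Delta)}^2\Big)^{q/2}\le
\Big(\sum_{\tau'}m_{\tau'}\Big)^{q/2-1}\sum_{\tau'}m_{\tau'}^{1-q/2}\|F_{\tau'}\|_{L^q(2\Delta)}^q .
\]
Since $\sum_{\tau'}m_{\tau'}=m_\tau$, we obtain \eqref{step} on dividing by
$m_\tau^{q/2-1}$ and summing over $\Delta$ and $\tau$.

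The weights decrease when a cube is subdivided. So the triangle inequality lets us
pass from $F$ to cubes of side $K^{-2}$, and from cubes of side less than
$K^2R^{-1/2}$ to the cubes $\theta$, at a cost $K^{O(1)}$. In between we apply
\eqref{step} $O(1/\delta)$ times. Up to a rapidly decaying error, this gives
\[
\int_B|F|^qm^{1-q/2}\lesssim R^{q\nu\beta/2+O(\delta)}S(R^{-1/2},2B).
\]
Finally, $|F_\theta|\lesssim R^{-d/4}m_\theta^{1/2}$ by \eqref{packet} and the
Cauchy--Schwarz inequality. Thus
\[
S(R^{-1/2},2B)\lesssim R^{-dq/4}\int_{2B}m\lesssim R^{1+\frac d2-\frac{dq}4}\sum_{P\in\W}|c_P|^2 .
\]
As $1+\frac d2-\frac{dq}4=\frac q2(1-(d+2)\beta)$, the lemma follows.
\end{proof}

The positive part of Theorem \ref{thm1} rests on the following proposition. For a
single phase and $n$ odd, the resulting $L^{p_0}\to L^{q_0}$ bound is contained in
\cite[Corollary 1.10]{BHR}.

\begin{proposition}\label{vertex}
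Let $\phi$ be admissible and $L<4$. Let $R\le\ld$ be a power of $4$ and $B$ a cube
of side $R$. Then
\[
\|Tf\|_{L^{q_0}(B)}\lesssim_{\e,L}R^\e\|f\|_{p_0,R},\qquad\operatorname{supp}f\subset B^d_L .
\]
\end{proposition}

\noindent{\bf Sufficiency of the conditions.}
In the $(\frac1p,\frac1q)$-plane consider the broken line $\mathcal L$ through
\[
(1,0),\qquad\big(\tfrac12,\tfrac1{\qs}\big),\qquad\big(\tfrac1{p_0},\tfrac1{q_0}\big),
\qquad\text{and, if $n$ is even,}\quad\big(\tfrac1{q_1},\tfrac1{q_1}\big).
\]
Let $\phi$ be reduced. We interpolate \eqref{stein}, Proposition \ref{vertex} and
Theorem \ref{HIthm}. At every point of $\mathcal L$ we get
\begin{equation}\label{local}
\|Tf\|_{L^q(B\cap\{|z|\le2\ld\})}\lesssim_\e r^\e\|f\|_p
\end{equation}
for all balls $B$ of radius $r\ge1$ and all $f$ supported in $B^d_3$. The successive
segments of $\mathcal L$ give equality in \eqref{A}, in \eqref{B}, and in the first
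inequality for even $n$ in \eqref{C}. Hence every pair allowed by Theorem
\ref{thm1} is obtained from a point of $\mathcal L$ by increasing $p$, and
\eqref{eps} follows from H\"older's inequality.

\medskip
\noindent{\bf Necessity of the conditions.}
An estimate with $q<2$ implies one with $q=2$, by interpolation with
$L^p\to L^\infty$. So we may assume $q\ge2$. Let
$\phi=x\cdot\om+\frac12\langle A(t)\om,\om\rangle$, where the block diagonal matrix
$A(t)$ consists of $\nu$ copies of $H(t)$ and $\lfloor\sigma/2\rfloor$ copies of
$J(t)$,
\[
H(t):=\begin{pmatrix}0&t\\t&t^2\end{pmatrix},\qquad
J(t):=\begin{pmatrix}t&t^2\\t^2&t+t^3\end{pmatrix},
\]
and of one block $(t)$ if $n$ is even. The blocks $H$ and $J$ come from \cite{B2}
and \cite{BG}, and they are combined as in \cite{HI,BHR}. Let the amplitude have
small support and equal $1$ near the origin. Then $T^\ld$ is of H\"ormander type and
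has signature $\sigma$.

We test \eqref{eps} on tensor products of functions $g$, one for each block, all
supported very near the origin. For $|z|\le c\ld$, the function $T^\ld f$ is the
product of the corresponding evolutions $u$. Suppose that $u(\cdot,t)$ decays
rapidly outside a set $X_t\subset\{|x|\ll\ld\}$. By Plancherel's theorem and
H\"older's inequality,
\[
\|u(\cdot,t)\|_{L^q(X_t)}\gtrsim|X_t|^{-\beta}\|g\|_2 .
\]
We use four choices of $g$. For each of them $X_t$ is found by integration by
parts, and we record the resulting lower bound for $\|u(\cdot,t)\|_q/\|g\|_p$, up to
a factor $\ld^{-\e}$. Here $s=t/\ld$, and $\zeta$ is a bump function with small
support.
\begin{enumerate}
\item[(a)] On a block of size $k$, take $g=\zeta(\ld^{1/2}\om)$. Then
$X_t=\{|x|\le\ld^{1/2+\e}\}$, and the bound is $\ld^{-k(\alpha+\beta)/2}$.
\item[(b)] On a block $H$, take $g=e^{i\ld\om_1^2/2}\zeta(\om)$. The total phase is
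$x\cdot\om+\frac\ld2(\om_1+s\om_2)^2$. Thus $|x_2-sx_1|\le\ld^\e$ on $X_t$, and the
bound is $\ld^{-\beta}$.
\item[(c)] On a block $J$, take
$g=\sum_\xi e^{i\ld\xi_2\om_1}\zeta(\ld^{1/2}(\om-\xi))$, where $\xi$ runs over the
points of $\ld^{-1/2}\Z^2$ in a small disc. Then $\|g\|_p\sim\|g\|_2\sim1$. The term
$\xi$ is concentrated within $\ld^{1/2+\e}$ of the point
\[
-\ld\big(J(s)\xi+(\xi_2,0)\big)=-\ld\big(s\xi_1+(1+s^2)\xi_2\big)(1,s).
\]
Thus $|x_2-sx_1|\lesssim\ld^{1/2+\e}$ on $X_t$, and the bound is $\ld^{-3\beta/2}$.
\item[(d)] On the block $(t)$, take $g=\zeta$. The bound is $\ld^{-\beta}$.
\end{enumerate}
The integration in $t$ contributes $\ld^{1/2-\beta}$. Using (a) on all blocks, we
find that \eqref{eps} requires $(n+1)\beta+(n-1)\alpha\ge1$, which is \eqref{A}.
Using (b) on the blocks $H$ and (a) on the others, we get
$(n+1)\beta+\sigma\alpha\ge1$, which is \eqref{B}.

Now use (b) and (c) on all blocks of size two. For $n$ odd this gives
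$(n+1+\frac\sigma2)\beta\ge1$, that is, $q\ge q_0$. For $n$ even, the choices (a) and
(d) on the last block give
\[
\big(n+1+\tfrac{\sigma-1}2\big)\beta+\alpha\ge1\qquad\text{and}\qquad
\big(n+1+\tfrac{\sigma-1}2\big)\beta+\beta\ge1 .
\]
These are the two inequalities in \eqref{C}.

It remains to prove the proposition. As in \cite{WW,BHR}, we combine refined
decoupling with a two-ends argument. For the latter we use the bush decomposition
of Bourgain \cite{B1} and Wolff \cite{Wo}.

\begin{proof}[\bf The proof of Proposition \ref{vertex}]
Write $(p,q)=(p_0,q_0)$. Then $2\le p\le q$ and
\begin{equation}\label{num}
\tfrac1p=\tfrac14+\tfrac1{2q},\qquad\alpha=\tfrac\beta2,\qquad(d+2-\nu)\beta+d\alpha=1 .
\end{equation}
Let $s_*$ be the infimum of those $s>0$ for which the estimate holds for every $L<4$
with $R^s$ in place of $R^\e$. Trivially $s_*\le n$. Suppose that $s_*>0$. Take
$s>s_*$, a small $\delta>0$, and a power of four $K\sim R^\delta$.

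The packets with $|c_P|\le R^{-10n}\|f\|_2$ are harmless. The others fall into
$O(\log R)$ classes $\W$, on each of which $|c_P|\sim c$ for some $c$. Fix one class
and put $M:=\#\W$. By \eqref{orth},
\begin{equation}\label{cM}
cM^{1/p}\lesssim\Big(\sum_\theta\|f\|_{L^2(\theta)}^p\Big)^{1/p}=R^{-d\alpha/2}\|f\|_{p,R}.
\end{equation}
To each $P$ we attach the tube $\{z\in B:|\p_\om\Phi(z;\om_\theta)-v|\le KR^{1/2}\}$.
Consider the tubes containing two given points at distance at least $R/K$. By
\eqref{twopt}, their centers $\om_\theta$ lie in a ball of radius $O(K^2R^{-1/2})$.
So there are $O(K^{3d})$ such tubes.

As long as some point of $B$ lies in more than $M^{1/2}$ of the remaining tubes, we
remove these tubes and call them a bush rooted at that point. This produces at most
$M^{1/2}$ bushes. Divide $B$ into cubes $B'$ of side $R/K$. We write $P\sim B'$ if
$P$ belongs to a bush whose root is within $R/K$ of $B'$.

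Each $P$ is related to $O(1)$ cubes. Put $f^{B'}:=\sum_{P\sim B'}f_P$. By
\eqref{orth} and $2\le p\le q$, we have
$\sum_{B'}\|f^{B'}\|_{p,R}^q\lesssim\|f\|_{p,R}^q$. For large $R$ the functions
$f^{B'}$ are supported in $B^d_{(L+4)/2}$. Since
$\|\cdot\|_{p,R/K}\le\|\cdot\|_{p,R}$, the choice of $s$ gives
\begin{equation}\label{related}
\Big(\sum_{B'}\|Tf^{B'}\|_{L^q(B')}^q\Big)^{1/q}\lesssim(R/K)^s\|f\|_{p,R}.
\end{equation}

A point of $B'$ lies in at most $M^{1/2}$ tubes which belong to no bush. It lies in
$O(K^{3d})$ tubes of each bush which is not related to $B'$. Choose $N$ in
\eqref{packet} so large that $MK^{-N}\lesssim1$. Then
\[
\sum_{P\not\sim B'}|c_P|^2w_P\lesssim c^2K^{3d}M^{1/2}\qquad\text{on }B'.
\]
Lemma \ref{refined}, together with \eqref{num} and \eqref{cM}, yields
\[
\Big\|\sum_{P\not\sim B'}Tf_P\Big\|_{L^q(B')}\lesssim
R^{d\alpha/2+O(\delta)}\,cM^{\frac14+\frac1{2q}}\lesssim R^{O(\delta)}\|f\|_{p,R}.
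\]
We sum over the $K^n$ cubes, add \eqref{related}, and sum over the classes. Letting
$s$ tend to $s_*$, we find $s_*\le\max\{(1-\delta)s_*,C\delta\}$ with $C$ independent
of $\delta$. This is false for small $\delta$. Hence $s_*=0$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec4}

We begin with an off-diagonal version of Tao's $\e$-removal lemma \cite{Tao} for
variable coefficients; compare \cite{BG,GHI}. It is valid for every signature.

\begin{lemma}\label{removal}
Let $\phi$ be admissible, $2\le p\le q<\tilde q<\infty$, and let $\Omega^+$ be the
$1$-neighborhood of a measurable set $\Omega\subset\R^n$. Suppose that
\[
\|Tf\|_{L^q(B\cap\Omega^+)}\lesssim_\e r^\e\|f\|_p
\]
for all $\e>0$, all balls $B$ of radius $r\ge1$ and all $f$ supported in $B^d_3$.
Then $\|Tf\|_{L^{\tilde q}(\Omega)}\lesssim\|f\|_p$ for all $f$ supported in $B^d_1$.
\end{lemma}

\begin{proof}
By Fourier expansion in $\om$, estimates of this kind persist when we insert an
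amplitude with bounded $\om$-derivatives. In particular the hypothesis holds for the
derivatives of $Tf$. Let $\Lambda$ be the intersection of $\Omega$ with a translate
of $\Z^n$. By Sobolev embedding, the hypothesis holds with $\ell^q(B\cap\Lambda)$ on
the left. For a finitely supported sequence $c$ on $\Lambda$, put
\[
G_c(\om):=\sum_zc_ze^{-i\phi^\ld(z;\om)}.
\]
If $c$ is supported in a ball $B(z_B,r)$, duality gives
$\|G_c\|_{L^{p'}(B_3^d)}\lesssim r^\e\|c\|_{q'}$. The same bound holds for
$r^{-|\gamma|}\p_\om^\gamma(e^{i\phi^\ld(z_B;\cdot)}G_c)$, again by Fourier expansion.
Cover $B^d_1$ by a grid of cubes $\vartheta$ of side $(10dr)^{-1}$. Sobolev embedding
on each $2\vartheta$ gives
\begin{equation}\label{sup}
\Big(\sum_\vartheta|\vartheta|\sup_{2\vartheta}|G_c|^{p'}\Big)^{1/p'}\lesssim r^\e\|c\|_{q'}.
\end{equation}

Let $Z\subset\Lambda$ have $M$ points, and let $|c|\le\chi_Z$. We claim that for
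every $\delta>0$,
\begin{equation}\label{claim}
\|G_c\|_{L^{p'}(B_1^d)}\lesssim_\delta M^{1/q'+\delta}.
\end{equation}
Suppose first that $c=\sum_ic^i$, where the $c^i$ are supported in balls of radius
$r$ at mutual distance $\gtrsim(Mr)^{C}$. If $C=C(n)$ is large, then \eqref{disp},
applied to a bump function adapted to $2\vartheta$, shows that
\[
\frac1{|\vartheta|}\int_\vartheta|G_c|^2\lesssim1+\sum_i\sup_{2\vartheta}|G_{c^i}|^2 .
\]
Since $q'\le p'\le2$, H\"older's inequality and \eqref{sup} give
\begin{equation}\label{sparse}
\|G_c\|_{L^{p'}(B_1^d)}\lesssim1+r^\e\Big(\sum_i\|c^i\|_{q'}^{p'}\Big)^{1/p'}\lesssim r^\e M^{1/q'}.
\end{equation}

The general case reduces to this one by Tao's covering argument, which we recall.
Fix $k\ge1$, and set $r_0=1$ and $r_j=(2Mr_{j-1})^C$. For $1\le j\le k$, let $Z_j$
consist of those $z\in Z$ for which $j$ is the least positive integer with
$\#(Z\cap B(z,r_j))\le M^{j/k}$. Choose a maximal $2r_{j-1}$-separated subset of
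$Z_j$. The balls of radius $r_{j-1}$ about its points are disjoint, and each contains
at least $M^{(j-1)/k}$ points of $Z$. Hence at most $M^{1/k}$ of the chosen points
lie within $r_j/2$ of any one of them. The chosen points therefore split into
$O(M^{1/k})$ families which are $r_j/2$-separated. To each family we apply
\eqref{sparse} with $r=2r_{j-1}$. Taking $k$ large and then $\e$ small, we obtain
\eqref{claim}.

By duality, \eqref{claim} says that $T$ maps $L^p(B^d_1)$ to weak $\ell^{s}(\Lambda)$
for every $s>q$, and hence to $\ell^{\tilde q}(\Lambda)$. We conclude by integrating
over the translates of $\Z^n$.
\end{proof}

\noindent{\bf Proof of (i).}
For $q\ge\qs$ we use \eqref{stein}. If $q<\qs$ and the inequalities are strict,
there is a point $(1/\bar p,1/\bar q)$ of $\mathcal L$ with $\bar p\le p$ and
$\bar q<q$. It satisfies $2\le\bar p\le\bar q$. We apply \eqref{local} and Lemma
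\ref{removal} with $\Omega=\{|z|\le\ld\}$.

\medskip
From now on the phase is definite, so that $\nu=0$ and $q_0=2\frac{3n+1}{3n-3}$.
The point $(p_0,q_0)$ then lies on the critical line. We need a uniform bilinear
estimate for some exponent below $\qs$. With an $\e$-loss, the optimal exponent is
due to Lee \cite{Lee}. Any exponent will do for us, and this allows a short proof.

\begin{proposition}\label{bil}
There is $q_2\in(2,\qs)$ with the following property. Let $\phi$ be admissible and
definite, and let $f_1,f_2$ be supported in subsets of $B^d_1$ at distance at least
$\kappa>0$. Then
\[
\|Tf_1\,Tf_2\|_{L^{q_2/2}(\Sigma_\ld)}\lesssim_\kappa\|f_1\|_2\|f_2\|_2 .
\]
\end{proposition}

We first deduce part (ii) from this proposition. The Whitney decomposition in Step 1
is that of Tao--Vargas--Vega \cite{TVV}. Its use to detect concentration in
frequency is familiar from refined Strichartz estimates \cite{BV}.

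\medskip
\noindent{\bf Proof of (ii).}
Let $\phi$ be reduced. All functions of $\om$ below are supported in $B_1^d$, and all
norms in $z$ are taken over $\Sigma_\ld$. By \eqref{stein} and H\"older's
inequality, we need only consider $(p,q)$ on the critical line with $q_0<q<\qs$. On
this open segment $p<q$. So, by the Marcinkiewicz interpolation theorem, it suffices
to prove the restricted weak type estimate at each of its points.

We record two rescaled estimates. Fix $(p_3,q_3)$ on the critical line with
$q_0<q_3<q$, and let $p_3<\tilde p<p_0$. The point $(\tilde p,\bar q)$ of the critical
line has $q_0<\bar q<q_3$. By Proposition \ref{vertex}, \eqref{stein} and Lemma
\ref{slab}, it satisfies the hypothesis of Lemma \ref{removal} with
$\Omega=\Sigma_\ld$. So admissible phases obey a uniform $L^{\tilde p}\to L^{q_3}$
bound. By \eqref{resc2},
\begin{equation}\label{lin}
\|Tg\|_{q_3}\lesssim\rho^{d(1/p_3-1/\tilde p)}\|g\|_{\tilde p}
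\qquad\text{if }\operatorname{diam}\operatorname{supp}g\lesssim\rho .
\end{equation}
Next, suppose that the supports of $g_1$ and $g_2$ are at distance at least $\rho$,
and that their union has diameter $O(\rho)$. Proposition \ref{bil} and \eqref{resc}
give
\begin{equation}\label{bil2}
\|Tg_1\,Tg_2\|_{q_2/2}\lesssim\rho^{-\gamma}\|g_1\|_2\|g_2\|_2,\qquad
\gamma:=\tfrac{2(d+2)}{q_2}-d>0 .
\end{equation}
When $\ld\rho^2\lesssim1$, we use \eqref{resc2} for each factor instead.

Let $|f|\le\chi_E$, $0<h\le|E|$ and $U:=\{z\in\Sigma_\ld:|Tf(z)|>h\}$. For larger $h$
this set is empty. Put
\[
D:=2|E|/h\ge2,\qquad\rho_0:=|E|^{1/d},\qquad V:=\rho_0^{-(d+2)}.
\]
Every pair $(\bar p,\bar q)$ on the critical line satisfies
\begin{equation}\label{DV}
h^{-\bar q}|E|^{\bar q/\bar p}\sim D^{\bar q}V .
\end{equation}
So we must show that $|U|\lesssim D^qV$, and we may neglect sets of measure $O(V)$.
The constants $A_1,A_2,A_3$ below will not depend on $\tilde p$.

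\smallskip
\emph{Step 1: reduction to a square function.}
Let $A_1:=2/\gamma$. If $D^{A_1}\rho_0\ge\frac12$, then \eqref{lin} with
$\rho=D^{A_1}\rho_0$ gives the claim once $\tilde p$ is close to $p_3$. Otherwise,
choose a dyadic $\rho_1\in[D^{A_1}\rho_0,2D^{A_1}\rho_0)$. For a dyadic cube $\tau$
let $F_\tau:=T(f\chi_\tau)$. Write $\tau\sim\tau'$ if the two cubes have the same
side and do not touch, but their parents touch. Then
\[
|Tf|^2\lesssim\sum_{\tau\text{ of side }\rho_1}|F_\tau|^2+
\sum_{\rho_1\le\rho<1}\ \sum_{\tau\sim\tau'\text{ of side }\rho}|F_\tau F_{\tau'}| .
\]
By \eqref{bil2}, the double sum has $L^{q_2/2}$ norm $O(\rho_1^{-\gamma}|E|)$. The set
where it is $\gtrsim h^2$ therefore has measure
\[
\lesssim\big(D^{2-\gamma A_1}\rho_0^{-\gamma-d}\big)^{q_2/2}=V .
\]
So we may assume that $\sum_\tau|F_\tau|^2\gtrsim h^2$ on $U$. Here and below $\tau$
has side $\rho_1$.

\smallskip
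\emph{Step 2: removal of the light cubes.}
Call $\tau$ heavy if $|E\cap\tau|\ge D^{-A_2}|E|$, and light otherwise. Fix
$(p_4,q_4)$ on the critical line with $1<p_4<2$. By \eqref{stein},
\[
\Big\|\sum_{\tau\text{ light}}|F_\tau|^2\Big\|_{q_4/2}\lesssim
\sum_{\tau\text{ light}}|E\cap\tau|^{2/p_4}\le D^{-A_2(2/p_4-1)}|E|^{2/p_4}.
\]
Choose $A_2$ with $A_2(2/p_4-1)=2$. By \eqref{DV}, the light cubes contribute
$\gtrsim h^2$ only on a set of measure $O(V)$. Thus we may assume that, for some
constant $c>0$,
\begin{equation}\label{heavy}
\sum_{\tau\text{ heavy}}|F_\tau|^2\ge ch^2\qquad\text{on }U .
\end{equation}
There are at most $D^{A_2}$ heavy cubes.

\smallskip
\emph{Step 3: separation of the clusters.}
Let $A_3\ge A_1$. Join two heavy cubes if their distance is at most $D^{A_3}\rho_0$,
and let $\mathcal C_k$ be the connected components of this graph. Each of them has
diameter $O(D^{A_2+A_3}\rho_0)$. If $\tau$ and $\tau'$ lie in different components,
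then \eqref{bil2} gives
\[
\big|\{|F_\tau F_{\tau'}|>\tfrac c2D^{-A_2}h^2\}\big|\lesssim D^{(2+A_2-\gamma A_3)q_2/2}\,V .
\]
There are at most $D^{2A_2}$ such pairs. For $A_3$ large, the union of these sets has
measure $O(V)$, and we neglect it.

Put $S_k:=\sum_{\tau\in\mathcal C_k}|F_\tau|^2$. On what is left of $U$ we have
$\sum_{k\ne l}S_kS_l\le c^2h^4/4$, and so
\[
\Big(\sum_kS_k\Big)^2\le\Big(\max_kS_k\Big)\sum_kS_k+\frac{c^2h^4}4 .
\]
With \eqref{heavy}, this shows that $\max_kS_k\ge ch^2/2$ there.

Let $E_k$ be the part of $E$ in the cubes of $\mathcal C_k$. By Khintchine's
inequality and \eqref{lin},
\[
\|S_k^{1/2}\|_{q_3}\lesssim\big(D^{d(A_2+A_3)}|E|\big)^{1/p_3-1/\tilde p}|E_k|^{1/\tilde p}.
\]
Since $q_3\ge\tilde p$, we have $\sum_k|E_k|^{q_3/\tilde p}\le|E|^{q_3/\tilde p}$.
Chebyshev's inequality and \eqref{DV} now give
\[
|U|\lesssim V+D^{dq_3(A_2+A_3)(1/p_3-1/\tilde p)}D^{q_3}V .
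\]
This is $O(D^qV)$ when $\tilde p$ is close enough to $p_3$, and (ii) follows.

\medskip
Only the bilinear estimate is left. We localize by a Tomas--Stein argument, as in
\cite{TV}. On each cube we then combine refined decoupling with transversality, in
the manner of \cite{DGL}.

\begin{proof}[\bf The proof of Proposition \ref{bil}]
Let $\|f_1\|_2=\|f_2\|_2=1$, so that $|Tf_i|\lesssim1$. We shall find $c_1=c_1(n)>0$
such that, for small $h$,
\begin{equation}\label{min}
|U|\lesssim h^{-\qs+c_1},\qquad U:=\{z\in\Sigma_\ld:|Tf_1(z)|>h,\ |Tf_2(z)|>h\}.
\end{equation}
This suffices. Indeed, if $|Tf_1Tf_2|>h^2$, then either both factors exceed
$h^{1+\delta}$ or one of them exceeds $h^{1-\delta}$. For a small $\delta>0$,
\eqref{min} and \eqref{stein} bound the measure of this set by $h^{-\qs+c_2}$ with
$c_2>0$. Any $q_2\in(2,\qs)$ with $q_2>\qs-c_2$ then works.

Note that $|U|<\infty$ by \eqref{stein}. Put $R:=(C_0/h)^{4/d}$ with $C_0$ large, so
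that $Rh^{-2}\sim h^{-\qs}$. If $\ld\le R^{1/2}$, then \eqref{energy} gives
$|U|\lesssim R^{1/2}h^{-2}$, and we are done. Otherwise let $\ell$ be the largest
power of $4$ not exceeding $\min\{R,\ld\}$, and tile $\R^n$ by cubes $B$ of side
$\ell$.

Choose smooth cutoffs $\chi_i$, equal to $1$ on $\operatorname{supp}f_i$, with
derivatives $O_\kappa(1)$ and with supports in $B^d_2$ at distance at least
$\kappa/2$. Let $T_ig:=T(\chi_ig)$. If $z,z'\in\Sigma_\ld$ and $|z-z'|\ge100\ell$, the
kernel of $T_iT_i^*$ is $O(R^{-d/2})$. For $R\le\ld$ this is \eqref{disp}. For
$R>\ld$ we have $|x-x'|\ge10|t-t'|$, and we use the faster decay in Lemma
\ref{basic}. Hence, for $g\in L^2(U)$,
\[
|\langle g,Tf_i\rangle|^2\le\|T_i^*g\|_2^2\lesssim
\sum_B\|T_i^*(g\chi_B)\|_2^2+R^{-d/2}|U|\,\|g\|_2^2 .
\]
By the Hahn--Banach and Riesz representation theorems, there are $f_{i,B}$ and $e_i$
such that
\[
Tf_i=T_if_{i,B}+e_i\ \text{ on }U\cap B,\qquad
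\sum_B\|f_{i,B}\|_2^2\lesssim1,\qquad\|e_i\|_{L^2(U)}^2\lesssim R^{-d/2}|U| .
\]
The constants here do not depend on $C_0$, and $R^{-d/2}=h^2/C_0^2$. So for large
$C_0$ we have $|e_1|,|e_2|\le h/2$ on at least half of $U$. Thus
$|U|\le2\sum_B|U_B|$, where
\[
U_B:=\{z\in B:|T_1f_{1,B}(z)|>h/2,\ |T_2f_{2,B}(z)|>h/2\}.
\]

Fix $B$. Decompose $\chi_if_{i,B}$ into wave packets at scale $\ell$, and let $m_i$ be
the corresponding weight from Lemma \ref{refined}. Let $P_1$ and $P_2$ be packets of
the two functions. By \eqref{twopt}, the set where both $w_{P_1}$ and $w_{P_2}$ are at
least $s^{-N}$ has diameter $O_\kappa(s\ell^{1/2})$. Since $N>n$, it follows that
$\int_Bw_{P_1}w_{P_2}\lesssim\ell^{n/2}$, and so $\int_Bm_1m_2\lesssim\ell^{n/2}$.

Each $m_i$ is comparable to a constant on every cube of side $\ell^{1/2}$. Therefore
the set
\[
X:=\{z\in B:m_1(z)>\ell^{-1/8},\ m_2(z)>\ell^{-1/8}\}
\]
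is covered by $O(\ell^{1/4})$ such cubes. Its projection to the $t$-axis has measure
$O(\ell^{3/4})$, so \eqref{energy} gives
\[
|U_B\cap X|\lesssim\ell^{3/4}h^{-2}\|f_{1,B}\|_2^2 .
\]
Outside $X$ we apply Lemma \ref{refined} with $q=\qs$ and $\mu=\ell^{-1/8}$. Here
$\nu=0$ and $\beta=\frac1{d+2}$, so we get
\[
|U_B\setminus X|\lesssim\ell^{\e-\frac1{4d}}h^{-\qs}\big(\|f_{1,B}\|_2^2+\|f_{2,B}\|_2^2\big).
\]
Summing over $B$ and using $R^{1/2}\lesssim\ell\le R$, we obtain
\[
|U|\lesssim\big(R^{-1/4}+R^{\e-\frac1{8d}}\big)h^{-\qs}.
\]
This is \eqref{min}, and the proof of Theorem \ref{thm2} is complete.
\end{proof}

\section{appendix}

\noindent{\bf An application to eigenfunctions.}
Sogge's bound $\|e_\ld\|_q\lesssim\ld^{\frac{n-1}2-\frac nq}\|e_\ld\|_2$ fails on the
sphere for $q<\qs$. Theorem \ref{thm2} shows that it survives below $\qs$ if the
$L^2$ norm is replaced by a suitable $L^p$ norm.

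\begin{corollary}
Let $(M,g)$ be a smooth compact Riemannian manifold without boundary, of dimension
$n\ge3$. Let $-\Delta_ge_\ld=\ld^2e_\ld$ with $\ld\ge1$. If $q>2\frac{3n+1}{3n-3}$
and \eqref{A} holds, then
\[
\|e_\ld\|_{L^q(M)}\lesssim\ld^{\frac{n-1}2-\frac nq}\|e_\ld\|_{L^p(M)}.
\]
\end{corollary}

\begin{proof}
By \cite[Section 5.1]{So}, $e_\ld$ is reproduced by an operator with kernel
\[
\ld^{\frac{n-1}2}e^{-i\ld d_g(z,y)}a_\ld(z,y)+\RD(\ld).
\]
Here $a_\ld$ is bounded in $C^\infty$ and is supported where $d_g(z,y)$ is comparable
to a small constant. We localize, and freeze a coordinate of $y$ whose level sets are
transverse to the geodesics from $z$. As the other coordinates vary, $\p_zd_g$
parametrizes a piece of the unit cosphere at $z$, which is an ellipsoid. So we obtain
H\"ormander-type operators with definite phases. The reduction of Section \ref{sec2}
is locally uniform in the frozen coordinate, and hence so is the constant in Theorem
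\ref{thm2}\,(ii). Rescaling $z$ produces the factor $\ld^{-n/q}$, and Minkowski's
inequality finishes the proof.
\end{proof}

On the critical line the exponent equals $\frac{n-1}2(\frac1p-\frac1q)$. It is
attained by the highest weight spherical harmonics.

\medskip
\noindent{\bf Remark on the remaining boundary cases.}
Theorem \ref{thm1} decides \eqref{eps} for all exponents. For the uniform estimate
\eqref{unif}, we do not treat the point $(p_0,q_0)$ for definite phases. Nor do we
treat the boundary points with $q<\qs$ which lie off the critical line. At all these
points one of the examples (b), (c), (d) of Section \ref{sec3} is part of an
extremal configuration. Such a configuration is not concentrated on a few frequency
balls of the size used in Section \ref{sec4}, so that argument does not apply.

\end{document}
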